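\documentclass{amsart}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Diff}{\mathrm{Diff}_{\lambda}(M)}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\D}{\mathbf{D}}

\begin{document}

\title{A JEWETT--KRIEGER THEOREM ON CLOSED MANIFOLDS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every ergodic automorphism of a nonatomic Lebesgue space is isomorphic to a minimal, uniquely ergodic, area-preserving homeomorphism of the two-torus which is $C^\infty$ outside a single point. The same holds on every closed connected oriented manifold of dimension at least two with a free circle action.
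\end{abstract}

\maketitle

\section{Introduction}

Let $T$ be an ergodic automorphism of a nonatomic Lebesgue probability space $(X,\mu)$. A homeomorphism of a compact metric space is \emph{strictly ergodic} if all its orbits are dense and it has exactly one invariant probability measure. It is a \emph{strictly ergodic model} of $T$ if, with this measure, it is isomorphic to $T$. The Jewett--Krieger theorem (see \cite{Je}, \cite{Kr}) provides such a model on a Cantor set for every $T$.\\

The search for models on manifolds goes back to von Neumann \cite{vN}. Lind and Thouvenot \cite{LT} represented every $T$ of finite entropy by an area-preserving homeomorphism of the torus. Chandgotia and Meyerovitch \cite{CM} obtained models on compact manifolds without restriction on the entropy. Neither result gives strict ergodicity. Developing a construction of Rees \cite{Re}, B\'eguin, Crovisier and Le Roux \cite{BCL1}, \cite{BCL2} took up the question of which systems have a strictly ergodic model on a manifold. They proved that, on a given closed manifold of dimension at least two, this class is stable under ergodic extensions. They also proved that on the two-torus it contains every system with an irrational eigenvalue. To our knowledge, it has remained open whether every $T$ has such a model on some closed manifold.\\

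We answer this question in the lowest possible dimension, with models that preserve volume and are smooth except at one point.

\begin{theorem}\label{T1}
Let $M$ be a closed connected oriented manifold of dimension at least two which admits a smooth free circle action, and let $\lambda$ be a smooth volume on $M$ of total mass one. For every ergodic automorphism $T$ of a nonatomic Lebesgue probability space there exist a homeomorphism $f:M\to M$ and a point $o\in M$ such that
\begin{enumerate}
\item $f$ is strictly ergodic, with invariant measure $\lambda$;
\item $(M,\lambda,f)$ is isomorphic to $(X,\mu,T)$;
\item $f$ is a $C^\infty$-diffeomorphism from $M\setminus\{o\}$ onto $M\setminus\{f(o)\}$.
\end{enumerate}
\end{theorem}

The theorem applies to $\mathbb{T}^m$ for $m\geq2$ and to the spheres $S^{2n+1}$ for $n\geq1$. The system $T$ may be an odometer, a mixing system of zero entropy, or a Bernoulli shift of finite or infinite entropy.

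The starting point is the idea behind Riquelme's counterexamples to Ruelle's inequality \cite{Ri}. By the cutting and stacking theorem of Arnoux, Ornstein and Weiss \cite{AOW}, an arbitrary system consists of translations along columns, together with a rule for restacking the columns. If the restacking is pushed to infinity, what is left is smooth, and all the complexity comes from infinity. Here one point of $M$ plays the role of infinity. The columns are orbits of conjugates of rational rotations, and they are restacked inside sets which shrink to that point.

Two new difficulties appear. First, on a closed manifold the points lying between the columns cannot be discarded, and their orbits must be equidistributed too. We separate the columns by slanted walls, which every orbit crosses quickly. Second, the periodic approximations must not impose an eigenvalue on $T$. We therefore build columns for every phase of the previous rotation, and choose each Rokhlin tower of $T$ only after the \emph{next} period is known.

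The approximation by conjugation is due to Anosov and Katok \cite{AK}. Its use to control all orbits comes from Fathi and Herman \cite{FH}, and slanted cells appear in \cite{FK}. Conjugating along a tower of discs in order to store information is an idea of \cite{Re} and \cite{BCL1}.

\begin{remark}
The singular point cannot be removed in general. A diffeomorphism of a closed manifold has finite entropy, and a $C^2$-diffeomorphism of a closed surface with positive entropy has periodic points \cite{Ka}. The recent preprint \cite{OA} gives a system of zero entropy with no smooth volume-preserving model on any compact manifold. Some hypothesis on $M$ is also needed, since a nonzero Euler characteristic forces periodic points. We do not treat manifolds without a free circle action.
\end{remark}

Section 2 collects facts on equidistribution, Rokhlin towers and volume-preserving diffeomorphisms. Section 3 contains the inductive step of the construction, and in Section 4 we pass to the limit.

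\section{Preliminaries}

Put $m=\dim M$ and denote the circle action by $(R_t)_{t\in\R/\Z}$. Averaging gives an invariant smooth volume, so by Moser's theorem \cite{Mo} we may assume that $\lambda$ is invariant. We write $\Diff$ for the group of $C^\infty$-diffeomorphisms preserving $\lambda$. Fix a Riemannian distance $d$ of diameter at most one, and let $d_0$ be the uniform distance between maps. For $r\geq1$, let $d_r$ be the maximum of $d_0$ and the $C^r$-distance given by a fixed embedding of $M$ in a Euclidean space.

\subsection{Equidistribution}
For probability measures on $M$ put
$$\D(\nu,\nu')=\sup\Big\{\Big|\int F\,d\nu-\int F\,d\nu'\Big| : F \text{ is $1$-Lipschitz}\Big\}.$$
This distance is jointly convex and induces the weak topology. If $\nu\geq(1-\varepsilon)\nu'$, then $\D(\nu,\nu')\leq\varepsilon$. The \emph{empirical measure} of a finite sequence is the average of the Dirac masses at its terms. If $g$ has order $q$, we denote by $e_g(y)$ the empirical measure of $y,gy,\dots,g^{q-1}y$.

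The following lemma shows that equidistribution survives an arbitrary restacking of the columns.

\begin{lemma}\label{robust}
Let $g$ be a homeomorphism of $M$ of order $q$, and let $V$ be a compact set such that $V,gV,\dots,g^{q-1}V$ are pairwise disjoint. Suppose that $\varepsilon>0$ and $\D(e_g(y),\lambda)\leq\varepsilon$ for all $y\in M$. Then there exists $\eta>0$ with the following property. If $f,\tilde g,\vartheta$ are homeomorphisms such that $\vartheta$ is the identity outside $V$, $d_0(\tilde g,g)<\eta$ and $d_0(f,\vartheta\tilde g)<\eta$, then every $f$-invariant probability measure $\nu$ satisfies $\D(\nu,\lambda)\leq2\varepsilon$.
\end{lemma}

\begin{proof}
Fix an integer $L>2/\varepsilon$ and a positive $\tau<\varepsilon/2$ smaller than the mutual distances of the sets $g^iV$, $0\leq i<q$. Choose $\eta$ so that, for $n\leq Lq$, the conditions $d(y_0,y)\leq\eta$ and $d(y_{i+1},gy_i)<2\eta$ for $i<n$ imply $d(y_i,g^iy)<\tau$ for $i\leq n$.

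Let $(y_n)_{n\geq0}$ be an orbit of $f$, and call $n\geq1$ a \emph{jump} if $\tilde gy_{n-1}\in V$. If $n$ is a jump, then $y_n$ is $\eta$-close to $V$. Otherwise $d(y_n,gy_{n-1})<2\eta$. Suppose that $n<n'$ are consecutive jumps with $n'-n\leq Lq$. The sequence $y_n,\dots,y_{n'-1},\tilde gy_{n'-1}$ shows that $g^{n'-n}V$ comes $\tau$-close to $V$, so $q$ divides $n'-n$.

Cut the orbit at its jumps, and cut each piece into blocks of length $q$. Apart from the first piece, only pieces longer than $Lq$ leave a remainder. The empirical measure of each block is $\tau$-close to some $e_g(y)$. Hence every limit of empirical measures of the orbit is within $\varepsilon+\tau+1/L\leq2\varepsilon$ of $\lambda$. Birkhoff's theorem gives the conclusion for ergodic $\nu$, and convexity gives it for all $\nu$.
\end{proof}

\subsection{Rokhlin towers}
For $q\geq1$, the space $X$ splits into at most $q$ ergodic components of $T^q$, all of the same measure. If $Y$ is one of them, $\mu_Y$ denotes the normalized restriction of $\mu$ to $Y$. A \emph{Rokhlin set of tolerance $\tau$} is a set $A\subset Y$ such that $A,TA,\dots,T^{q-1}A$ are pairwise disjoint, $q\mu(A)>1-\tau$ and $\mu(A\triangle T^qA)<\tau$.

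\begin{lemma}\label{rokhlin}
Rokhlin sets of every positive tolerance exist. As their tolerance tends to zero,
\begin{enumerate}
\item $q\mu(A\cap B)\to\mu_Y(B)$ for every fixed measurable $B\subset Y$;
\item $\mu_{Y'}(T^{-a}A)\to1/q$ for $0\leq a<q$, for every fixed $q'$ prime to $q$ and every ergodic component $Y'$ of $T^{q'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $C\subset Y$ of small positive measure, with first return time $r_C$ under $T$. The set $A=\{T^{lq}x: x\in C,\ l\geq0,\ (l+1)q\leq r_C(x)\}$ has $q$ disjoint iterates, and it satisfies $1-q\mu(A)\leq q\mu(C)$ and $\mu(A\triangle T^qA)\leq2\mu(C)$.

If $A$ has tolerance $\tau$, then $\mu(A\cap B)$ differs by at most $n\tau$ from
$$\int_A\frac1n\sum_{l<n}\mathbf 1_B\circ T^{lq}\,d\mu .$$
The integrand tends to $\mu_Y(B)$ in $L^1(Y)$ as $n\to\infty$, which proves (1).

The measure $\mu_{Y'}\leq q'\mu$ is $T^{q'}$-invariant. Hence $\mu_{Y'}(T^{-a}A)-\mu_{Y'}(T^{-b}A)\to0$ when $0\leq a,b<q$ and $b\equiv a+q'$ modulo $q$. Adding $q'$ permutes the residues cyclically, and the sum of the $q$ numbers $\mu_{Y'}(T^{-a}A)$ tends to one. This proves (2).
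\end{proof}

\subsection{Moving cells}
A \emph{cell} is the image of a compact convex subset of $\R^m$ under a smooth embedding of a neighbourhood. It is \emph{solid} if its interior is nonempty. A \emph{ball} is a smoothly embedded closed $m$-ball. A cell has arbitrarily small neighbourhoods which are balls.

We use three classical facts about a connected oriented manifold without boundary.
\begin{itemize}
\item Two orientation-preserving embeddings of a closed ball differ by a compactly supported isotopy \cite{Pa}.
\item Two volume forms which agree outside a compact set and have the same finite mass are exchanged by a compactly supported isotopy \cite{Mo}.
\item Two positive volume forms of the same finite mass are exchanged by a diffeomorphism \cite{GS}.
\end{itemize}
By the last fact, the interior of a solid cell is diffeomorphic to an open box, with volume preserved. In particular it contains disjoint balls of any finite list of positive volumes whose sum is less than its own volume.

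\begin{lemma}\label{move}
Let $N$ be a connected oriented manifold without boundary, of dimension at least two and of finite volume. Let $R$ generate a free action of $\Z/q\Z$ preserving volume and orientation. Consider a finite family of cells and a finite family of solid cells, called targets. Suppose that in each family all the images of the members under $R^i$, $0\leq i<q$, are pairwise disjoint. Assign a target to each cell, so that the cells assigned to any target have total volume less than that of the target. Then there is a compactly supported volume-preserving diffeomorphism, commuting with $R$, which maps each cell into the interior of its target.
\end{lemma}

\begin{proof}
Enlarge the cells to balls $K_l$, keeping the hypotheses. Choose embeddings $e_l$ of neighbourhoods of the $K_l$ into the interiors of their targets, preserving volume and orientation and with disjoint images.

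Work in the quotient by $R$. Apply the first fact to one ball at a time, in the complement of the balls already in place. This gives an isotopy whose end map agrees with $e_l$ near each $K_l$. The preimage in $N$ of each of these complements is connected. We can therefore make the centre of $K_l$ travel along a path whose lift ends at its image under $e_l$. The lifted end map then agrees with $e_l$ near $K_l$ as well.

Finally, the complement of the balls in the quotient is connected. The second fact corrects the volume by an isotopy supported in that complement, and this isotopy lifts to $N$.
\end{proof}

\section{Cutting and stacking near a rotation}

\subsection{Finite models}

\begin{definition}
A \emph{$\delta$-model} $\mathcal M$ consists of
\begin{itemize}
\item a map $h\in\Diff$ and an irreducible fraction $p/q$; we put $R=R_{p/q}$;
\item a solid cell $W$ such that $W,RW,\dots,R^{q-1}W$ are pairwise disjoint;
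\item an ergodic component $Y$ of $T^q$ and a finite partition $(Y_s)_{s\in S}$ of $Y$, with $\mu_s=\mu_Y(Y_s)>0$;
\item pairwise disjoint balls $O_s\subset\inte W$ such that $q\lambda(O_s)>(1-\delta)\mu_s$.
\end{itemize}
We put $g=hRh^{-1}$ and $V=h(W)$. The \emph{mesh} of $\mathcal M$ is the largest diameter of the sets $hR^iO_s$.
\end{definition}

Choose points $c_s\in O_s$. A Rokhlin set $A\subset Y$ defines a map $\phi_A:X\to M$ by
$$\phi_A(T^ix)=hR^ic_s\qquad(x\in A\cap Y_s,\ 0\leq i<q),$$
extended by a constant outside the tower.

A \emph{refinement} of $\mathcal M$ is a $\delta$-model with the same $h$, $p/q$, $W$ and $Y$, in which each pair $(Y_{s'},O_{s'})$ is contained in one of the pairs $(Y_s,O_s)$. Since the inequality on volumes is strict, we can refine $\mathcal M$ so that its partition is finer than a given finite partition of $Y$. We can also make the mesh arbitrarily small. To do so, fill almost all of each $O_s$ with finitely many disjoint small balls, and cut $Y_s$ in the same proportions.

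The rest of this section proves the following statement, in which primes refer to $\mathcal M'$.

\begin{prop}\label{step}
Let $\mathcal M$ be a $\delta$-model of mesh less than $\rho$, where $\rho\leq\delta\leq1/100$. Let $B\subset Y$ be measurable, and let $0<\delta'\leq\delta$, $\eta>0$ and $r\geq0$. There exist a $\delta'$-model $\mathcal M'$ with $q'>q$, a Rokhlin set $A\subset Y$ and a set $B'\subset Y'$ with the following properties.
\begin{enumerate}
\item[(i)] We have $g'=\vartheta\tilde g$, where $\vartheta,\tilde g\in\Diff$, the map $\vartheta$ is the identity outside $V$, $d_r(\tilde g,g)<\eta$ and $d_0(\tilde g^{-1},g^{-1})<\eta$. Moreover $V'\subset V$, and both $V'$ and $g'^{-1}V'$ have diameter less than $\eta$.
\item[(ii)] $\D(e_{g'}(y),\lambda)\leq12\delta$ for all $y\in V'$.
\item[(iii)] If $\D(e_g(y),\lambda)\leq\varepsilon$ for all $y\in V$, then $\D(e_{g'}(y),\lambda)\leq\varepsilon+7\delta$ for all $y\in M$.
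\item[(iv)] We have $q\mu(A)>1-\delta$, $q\mu(A\cap B)<\mu_Y(B)+\delta$ and $\mu_{Y'}(B')<\delta'$. If $x\in Y'_k\setminus B'$ and $y\in O'_k$, then
$$d\big(h'R'^iy,\phi_A(T^ix)\big)<2\rho$$
for at least $(1-8\delta)q'$ of the indices $0\leq i<q'$.
\end{enumerate}
\end{prop}

We will take $h'=hH_2H_1$. The map $H_1$ is chosen before $q'$ and sets the phases of the new columns. The map $H_2$ is chosen last and writes the itineraries of $T$ on them.

\subsection{Slanted strips}
Consider a subdivision $0=b_0<\dots<b_K=1$ and a \emph{slope} $0<\beta<\frac14\min_k(b_{k+1}-b_k)$. For $0\leq k<K$, the $k$-th \emph{strip} is the convex set
$$\{(u,t)\in\R\times[0,1]:\ b_k+\delta\beta/2\leq u-\beta t\leq b_{k+1}-\delta\beta/2\},$$
where the left inequality is dropped if $k=0$ and the right one if $k=K-1$. The strips are pairwise disjoint and have two elementary properties.
\begin{enumerate}
\item[(S1)] A segment $\{u\}\times[0,1]$ meets at most one of the gaps between the strips, in an interval of length at most $\delta$.
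\item[(S2)] This segment lies in the $k$-th strip if $b_k+2\beta\leq u\leq b_{k+1}-2\beta$.
\end{enumerate}

\subsection{The first conjugacy}
Choose solid cells $W_0,W_1$ with
$$\bigcup_sO_s\subset\inte W_1,\qquad W_1\subset\inte W_0,\qquad W_0\subset\inte W.$$
Note that $q\lambda(W_1)>1-\delta$. Choose also a ball $O^*\subset(\inte W)\setminus W_0$ such that $hO^*$ and $hR^{-1}O^*$ have diameter less than $\eta$.

The orbit space $M/S^1$ contains an open ball of full measure, over which the circle bundle is trivial. Let $Q=[0,1]^{m-1}$. Using \cite{GS}, we find a slightly larger concentric closed cube $Q^+$ and an equivariant embedding $\Psi$ of a neighbourhood of $Q^+\times\R/\Z$ into $M$, such that $\Psi^*\lambda$ is the Lebesgue measure times a constant $c\in(1-\delta'/3,1)$. We use the rescaled coordinates
$$[\xi,t]=\Psi(\xi,t/q),$$
and put $Z=\Psi(Q\times\R/\Z)$ and $\Delta=\{[\xi,0]:\xi\in Q\}$.

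Fix $0<\beta<\delta'/(12q)$. Let $\Sigma_0,\dots,\Sigma_{q-1}$ be the strips of slope $\beta$ for the subdivision into $q$ equal intervals. Define the cells
$$\Pi_a=\{[\xi,t]:\ \xi\in Q^+,\ \delta\leq t\leq1-3\delta,\ (\xi_1,t)\in\Sigma_a\}\qquad(0\leq a<q).$$

\begin{lemma}\label{first}
There exists $H_1\in\Diff$, commuting with $R$, such that
\begin{enumerate}
\item $H_1(\Delta)\subset\inte O^*$;
\item $H_1R^a(\Pi_a\cap Z)\subset W_1$ for $0\leq a<q$;
\item every circle orbit spends a fraction at least $1-5\delta$ of its time in the open set $H_1^{-1}\big(\bigcup_iR^i\inte W_1\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $P$ be the quotient of $M$ by $R$, with its normalized volume. The maps $R_{t/q}$ induce a free circle action on $P$, denoted by $t\cdot y$. The sets $\Delta$ and $\Pi_a$ project to disjoint cells of $P$, and we keep the same names for these cells and for the image of $Z$. Their union $C=\Delta\cup\bigcup_a\Pi_a$ contains no orbit.

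We claim that there are finitely many pairwise disjoint closed discs, transverse to the action and disjoint from $C$, whose relative interiors meet every orbit. Cover the orbit space by finitely many compact sets, each inside a trivializing chart, and treat these sets in turn. Let $C'$ be the union of $C$ and the discs chosen so far. It is closed and contains no orbit. Hence each point $\xi$ of the current compact set is the centre of a closed disc $D_\xi$ for which $D_\xi\times I_\xi$ misses $C'$, for some open arc $I_\xi$. Finitely many of the interiors of the $D_\xi$ cover the compact set. We add the corresponding discs $D_\xi\times\{t_\xi\}$, with distinct $t_\xi\in I_\xi$. This proves the claim.

Thicken the discs along the orbits to disjoint cells $C_l$ which miss $C$ and have total volume less than $\delta$. There is a smooth function $w_1>0$ on $P$ whose integral on each orbit is one, and more than $1-\delta$ of this integral comes from $\bigcup_l\inte C_l$. To get it, take a nonnegative function supported in these interiors and positive somewhere on each orbit, add a small constant, and divide by the orbit average.

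Let $\chi:P\to[0,1]$ be a smooth invariant function, equal to one on $Z$ and supported over $\inte Q^+$. Put
$$w=\chi+(1-\chi)w_1,\qquad u(y)=\int_0^1t\,\big(w(t\cdot y)-1\big)\,dt,\qquad\kappa(y)=u(y)\cdot y.$$
Integration by parts shows that the derivative of $u$ along the orbits is $w-1$. Thus $\kappa$ is a diffeomorphism which preserves each orbit and has derivative $w$ along it. It is the identity on $Z$.

Let $E=\bigcup_a\Pi_a\cup\bigcup_lC_l$. By (S1), orbits over $\inte Q^+$ spend time at least $1-5\delta$ in $\bigcup_a\inte\Pi_a$. Therefore the time spent by any orbit in $\kappa(\inte E)$, which is the integral of $w$ over the part of the orbit in $\inte E$, is at least
$$\chi(1-5\delta)+(1-\chi)(1-\delta)\geq1-5\delta.$$
On the other hand, counting separately inside and outside $Z$, the volume of $\kappa(E)$ is at most $(1-4\delta)+\delta+(1-c)<1-2\delta$.

Lift the cells $\kappa(\Pi_a)$ and $\kappa(C_l)$ to $M$, choosing for $\kappa(\Pi_a)$ the lift which contains $R^a(\Pi_a\cap Z)$. Their total volume is less than $\lambda(W_1)$. Apply Lemma \ref{move}, with target $W_1$ for these cells and target $O^*$ for $\Delta$.
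\end{proof}

\subsection{The new rotation}
Let $q'$ be a large integer with $pq'\equiv-1$ modulo $q$, and define the irreducible fraction $p'/q'=p/q+1/(qq')$. Put
$$R'=R_{p'/q'},\qquad G=H_1R'H_1^{-1},\qquad n=\lfloor q'/q\rfloor,\qquad\omega=(1-\delta'/3)\,q/q',$$
$$W'=\{[\xi,t]:\ \xi\in Q,\ 0\leq t\leq\omega\}.$$
The $q'$ iterates of $W'$ under $R'$ are pairwise disjoint, and $\lambda(W')=c(1-\delta'/3)/q'$. For $y=[\xi,t]\in W'$ we have
\begin{equation}\label{drift}
R'^iy=R^i\,y(i),\qquad\text{where } y(i)=[\xi,t+i/q'].
\end{equation}

Call a word $v\in S^n$ \emph{balanced} if, for every interval of indices $L$ and every $s\in S$,
$$\big|\#\{l\in L:v_l=s\}-|L|\mu_s\big|\leq\delta n\mu_s/3.$$
The \emph{word of} $x\in Y$ is defined by $T^{lq}x\in Y_{v_l}$ for $0\leq l<n$.

We fix $q'$ so large that $\delta n\geq100$ and the following conditions hold.
\begin{enumerate}
\item[(L1)] The map $\tilde g=hGh^{-1}$ satisfies the two inequalities in (i).
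\item[(L2)] For $0\leq i\leq q$ we have $R^iW_1\subset G^iW_0\subset R^i\inte W$ and $d_0(hG^i,hR^i)<\rho$.
\item[(L3)] We have $H_1W'\subset O^*$ and $H_1R'^{-1}W'\subset R^{-1}O^*$. The sets $G^iW_0$, $0\leq i<q$, miss $O^*\cup R^{-1}O^*$.
\item[(L4)] Every orbit of $G$ has at least $(1-6\delta)q'$ points in $\bigcup_iR^iW_1$.
\item[(L5)] The points of $Y$ whose word is not balanced have $\mu$-measure less than $\delta'/(8q)$.
\end{enumerate}
The first three conditions hold for large $q'$ because $G\to R$ in the $C^\infty$-topology and $W'$ shrinks to $\Delta$. For (L4), Lemma \ref{first}(3) and compactness give a continuous function with values in $[0,1]$, supported in the open set of that lemma, whose average on every circle exceeds $1-6\delta$. An orbit of $R'$ consists of $q'$ equally spaced points of a circle, and Riemann sums converge uniformly. Condition (L5) follows from Birkhoff's theorem for $T^q$ on $Y$.

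\subsection{The itineraries}
Only now do we choose the Rokhlin set $A\subset Y$. By Lemma \ref{rokhlin} we can take its tolerance $\tau$ so small that $(1+q')\tau<\delta'/8$, that $q\mu(A\cap B)<\mu_Y(B)+\delta$, and that
\begin{equation}\label{phases}
|\mu_{Y'}(T^{-a}A)-1/q|<\delta'/(4q)
\end{equation}
for all $0\leq a<q$ and all ergodic components $Y'$ of $T^{q'}$.

Say that $x\in X$ is \emph{regular}, with phase $a\in\{0,\dots,q-1\}$ and word $v$, if $v$ is balanced and
$$T^{a+lq}x\in A\cap Y_{v_l}\qquad(0\leq l<n).$$
By (L5), the points which are not regular have measure at most $\tau+qn\tau+\delta'/8<\delta'/4$. Fix a component $Y'$ in which they have $\mu_{Y'}$-measure less than $\delta'/4$.

We now construct a partition $(Y'_k)_{0\leq k<K}$ of $Y'$, whose atoms carry labels $(a_k,v^k)$ with $v^k$ balanced and $a_k$ nondecreasing in $k$, such that
\begin{itemize}
\item $0<\mu'_k=\mu_{Y'}(Y'_k)\leq\beta$, and $\sum_{a_k=a}\mu'_k=1/q$ for every $a$;
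\item outside a set $B''$ with $\mu_{Y'}(B'')<\delta'/2$, each $x\in Y'_k$ is regular with phase $a_k$ and word $v^k$.
\end{itemize}
Sort the regular points of $Y'$ by phase and word. Remove from each phase any excess of measure over $1/q$; by \eqref{phases}, less than $\delta'/4$ is removed in total. Let $B''$ consist of the removed points and the points which are not regular. Distribute $B''$ among the phases so that each has measure $1/q$, using any balanced word. Finally, cut the atoms into small pieces.

Put $b_k=\sum_{k'<k}\mu'_{k'}$, and let $\Sigma'_k$ be the strips of this subdivision for a very small slope $\beta'$. Since $c(1-\delta'/3)>1-\delta'$, we can choose $\beta'$ and balls
$$O'_k\subset\inte\{[\xi,t]\in W':\ b_k+2\beta'\leq\xi_1\leq b_{k+1}-2\beta'\}$$
such that $q'\lambda(O'_k)>(1-\delta')\mu'_k$.

Let $B'$ be the union of $B''$ and the atoms $Y'_k$ for which $[b_k,b_{k+1}]$ is not contained in $[a_k/q+2\beta,(a_k+1)/q-2\beta]$. These atoms have total measure at most $6q\beta<\delta'/2$. Hence $\mu_{Y'}(B')<\delta'$.

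\subsection{The second conjugacy}
For $0\leq a<q$, $0\leq k<K$ and $0\leq l<n$, consider the set
$$K_{a,k,l}=\{[\xi,t]\in\Pi_a:\ \xi\in Q,\ (\xi_1,t)\in\Sigma'_k,\ 0\leq t-(a+lq)/q'\leq\omega\},$$
and give it the \emph{letter} $v^k_l\in S$. The nonempty sets of this form are pairwise disjoint cells in a fundamental domain of $R$. By Lemma \ref{first}(2), the cells $H_1R^aK_{a,k,l}$ are pairwise disjoint subsets of $W_1$.

For $y\in W'$, a \emph{visit} of $y$ is a triple $(a,k,l)$ such that $y(a+lq)\in K_{a,k,l}$. Let $N(y)$ be the number of visits of $y$, and $N_s(y)$ the number of those with letter $s$.

\begin{lemma}\label{count}
For all $y\in W'$ and $s\in S$ we have $N(y)\geq(1-7\delta)n$ and
$$(1-8\delta)n\mu_s\leq N_s(y)\leq(1-2\delta)n\mu_s.$$
\end{lemma}

\begin{proof}
Let $\xi_1$ be the first coordinate of $y$. Consider the times $t\in[\delta,1-3\delta]$ for which $(\xi_1,t)$ lies both in some $\Sigma_a$ and in some $\Sigma'_k$. By (S1) they form at most three intervals, of total length between $1-6\delta$ and $1-4\delta$, and the pair $(a,k)$ is constant on each interval.

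An interval of length $\ell$ gives an interval of consecutive indices $l$, whose cardinality is within one of $\ell q'/q$. These indices lie in $[0,n)$ because $\delta n\geq100$. Hence $(1-7\delta)n\leq N(y)\leq(1-3\delta)n$. The letters of the visits form at most three subwords of balanced words, so $|N_s(y)-N(y)\mu_s|\leq\delta n\mu_s$.
\end{proof}

The map $y\mapsto y(a+lq)$ preserves volume, and the image of $W'$ under it contains $K_{a,k,l}$. So the cells with letter $s$ have total volume
$$\int_{W'}N_s\,d\lambda\leq\frac{(1-2\delta)n\mu_s}{q'}<\lambda(O_s).$$
Apply Lemma \ref{move} in $\inte W_0$, with the trivial group. We get $\theta\in\Diff$, supported in $\inte W_0$, which maps $H_1R^aK_{a,k,l}$ into $O_s$ whenever the letter of this cell is $s$.

Put $\theta_i=G^i\theta G^{-i}$. By (L2), the supports of $\theta_0,\dots,\theta_{q-1}$ are pairwise disjoint. Define
$$H_2=\theta_0\theta_1\cdots\theta_{q-1},\qquad h'=hH_2H_1 .$$
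Together with $p'/q'$, $W'$, $Y'$ and the pairs $(Y'_k,O'_k)$, this is the $\delta'$-model $\mathcal M'$. By construction and (L2),
\begin{equation}\label{block}
d\big(hH_2G^jz,\;hR^j\theta z\big)<\rho\qquad(z\in W_0,\ 0\leq j<q).
\end{equation}

\begin{proof}[Proof of Proposition \ref{step}]
(i) The map $\theta_q$ is supported in $W$, so it commutes with $\theta_1,\dots,\theta_{q-1}$. Since $GH_2G^{-1}=\theta_1\cdots\theta_q$, we obtain
$$H_2GH_2^{-1}=\theta_0\theta_q^{-1}G.$$
Thus $g'=\vartheta\tilde g$, where $\vartheta=h\theta_0\theta_q^{-1}h^{-1}$ is supported in $V$. By (L3), the map $H_2$ is the identity on $O^*\cup R^{-1}O^*$. Hence $V'\subset hO^*\subset V$ and $g'^{-1}V'\subset hR^{-1}O^*$.

(iii) An orbit of $g'$ is the image of an orbit of $G$ under $hH_2$. By (L2) and (L4), all but a fraction $6\delta$ of the orbit of $G$ is covered by disjoint blocks $z,Gz,\dots,G^{q-1}z$ with $z\in W_0$. By \eqref{block}, the image of such a block has empirical measure within $\rho$ of $e_g(h\theta z)$, and $h\theta z\in V$. The distance to $\lambda$ is therefore at most $\varepsilon+\rho+6\delta$.

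(ii) Let $y\in W'$, let $(a,k,l)$ be a visit of $y$ with letter $s$, and put $i=a+lq$. By \eqref{drift}, the point $z=H_1R'^iy=H_1R^ay(i)$ lies in $W_1$, and $\theta z\in O_s$. Then \eqref{block} gives
\begin{equation}\label{follow}
d\big(h'R'^{i+j}y,\;hR^jO_s\big)<\rho\qquad(0\leq j<q).
\end{equation}
The blocks of indices $[i,i+q)$ given by different visits are disjoint, since $W_1$ has $q$ disjoint iterates under $G$. They are contained in $[0,q')$ because $i/q'\leq1-3\delta$.

Let $\lambda_s$ be the normalized restriction of $\lambda$ to $\bigcup_jhR^jO_s$. By \eqref{follow} and the bound on the mesh, a block with letter $s$ has empirical measure within $2\rho$ of $\lambda_s$. By Lemma \ref{count}, these blocks occupy a fraction at least $(1-9\delta)\mu_s$ of the indices. Hence
$$\D\Big(e_{g'}(h'y),\sum_s\mu_s\lambda_s\Big)\leq9\delta+2\rho.$$
The definition of a $\delta$-model gives $\lambda\geq(1-\delta)\sum_s\mu_s\lambda_s$, and (ii) follows.

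(iv) The bounds on $A$ and $B'$ were obtained above. Let $x\in Y'_k\setminus B'$ and $y\in O'_k$. By (S2), every visit of $y$ has the form $(a_k,k,l)$. For such a visit, put $i=a_k+lq$ and $s=v^k_l$. Since $x$ is regular with phase $a_k$ and word $v^k$, we have $T^ix\in A\cap Y_s$. Thus $\phi_A(T^{i+j}x)=hR^jc_s$ for $0\leq j<q$. By \eqref{follow}, the required inequality holds on the whole block. The blocks contain $qN(y)\geq(1-8\delta)q'$ indices.
\end{proof}

\section{Proof of Theorem \ref{T1}}

\subsection{Choice of the models}
Put $\delta_j=2^{-j}/100$, and let $(\mathcal P_j)$ be an increasing sequence of finite partitions generating the $\sigma$-algebra of $X$. We construct $\delta_j$-models $\mathcal M_j$, and index by $j$ the objects attached to them. For $\mathcal M_0$ take $h=\mathrm{id}$, $p/q=0/1$, $Y=X$ and a single ball $O\subset\inte W$ with $\lambda(O)>1-\delta_0$. Put $B_0=\emptyset$ and $\rho_{-1}=\eta_{-1}=\delta_0$.

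Suppose that $\mathcal M_j$ and $B_j$ are given. First refine $\mathcal M_j$ so that each set $T^iY_s$, $0\leq i<q_j$, lies in one atom of $\mathcal P_j$. The compact sets $h_jR_j^iO_s$ are pairwise disjoint, where $R_j$ now denotes the rotation of $\mathcal M_j$. Let $\sigma_j>0$ be a lower bound for their mutual distances. Choose
$$0<\rho_j<\min(\sigma_j/8,\ \rho_{j-1}/2),$$
and refine again so that the mesh is less than $\rho_j$. If $j\geq1$, these refinements preserve property (iv) of the previous step.

For $j\geq2$, properties (ii) and (iii) of the two previous steps give
$$\D(e_{g_j}(y),\lambda)\leq12\delta_{j-2}+7\delta_{j-1}\leq16\delta_{j-2}\qquad\text{for all }y\in M.$$
Choose $0<\eta_j\leq\eta_{j-1}/2$. If $j\geq2$, we also require $3\eta_j$ to be less than the constant given by Lemma \ref{robust} for $g_j$, $V_j$ and $\varepsilon=16\delta_{j-2}$.

Now apply Proposition \ref{step} with $B=B_j$, $\delta'=\delta_{j+1}$, $\rho=\rho_j$, $\eta=\eta_j$ and $r=j$. We get $\mathcal M_{j+1}$, a set $B_{j+1}$, a Rokhlin set $A_j$ and a decomposition $g_{j+1}=\vartheta_j\tilde g_j$. We write $\phi_j=\phi_{A_j}$.

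\subsection{The limit map}
For $j\geq1$, property (i) gives
$$d_0(g_{j+1},g_j)\leq\eta_j+\diam V_j\leq\eta_j+\eta_{j-1},$$
$$d_0(g_{j+1}^{-1},g_j^{-1})\leq\eta_j+\diam g_j^{-1}V_j\leq\eta_j+\eta_{j-1}.$$
So $g_j$ converges uniformly to a homeomorphism $f$ which preserves $\lambda$, and
\begin{equation}\label{tail}
d_0(f,\vartheta_j\tilde g_j)=d_0(f,g_{j+1})\leq3\eta_j .
\end{equation}

The nested compact sets $V_j$ shrink to a point, which we write as $f(o)$. Let $C$ be a compact subset of $M\setminus\{o\}$. Since $\tilde g_j\to f$ uniformly, the set $\tilde g_j(C)$ misses $V_j$ for large $j$. Then $g_{j+1}=\tilde g_j$ on $C$, and $d_j(\tilde g_j,g_j)<\eta_j$. Hence $g_j\to f$ in the $C^\infty$-topology on compact subsets of $M\setminus\{o\}$. The limit is smooth and injective there, with nonvanishing Jacobian since it preserves $\lambda$. This proves assertion (3).

\subsection{Strict ergodicity}
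By \eqref{tail} and Lemma \ref{robust}, every $f$-invariant probability measure $\nu$ satisfies $\D(\nu,\lambda)\leq32\delta_{j-2}$ for all $j\geq2$. Hence $\nu=\lambda$. Every nonempty closed invariant set carries an invariant probability measure, and $\lambda$ has full support. So every orbit of $f$ is dense, which proves assertion (1).

\subsection{The isomorphism}
Let $x\in A_{j+1}\setminus B_{j+1}$, and apply property (iv) with $y$ equal to the point $c_k$ which defines $\phi_{j+1}(x)$. We get $d(\phi_{j+1}(T^ix),\phi_j(T^ix))<2\rho_j$ for all but $8\delta_jq_{j+1}$ of the indices $0\leq i<q_{j+1}$. The tower over $A_{j+1}$ has measure greater than $1-\delta_{j+1}$, and its part over $B_{j+1}$ has measure less than $2\delta_{j+1}$. Therefore
$$\mu\{x: d(\phi_{j+1}(x),\phi_j(x))\geq2\rho_j\}\leq8\delta_j+3\delta_{j+1}\leq10\delta_j.$$
By the Borel--Cantelli lemma, $\phi_j$ converges almost everywhere to a measurable map $\phi:X\to M$. Moreover,
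\begin{equation}\label{close}
\mu\{x:d(\phi(x),\phi_j(x))>4\rho_j\}\leq20\delta_j .
\end{equation}

The identity $\phi_j\circ T=g_j\circ\phi_j$ holds on the tower over $A_j$ except on its top level. So it holds outside a set of measure at most $\delta_j+1/q_j$, which tends to zero. Since $g_j\to f$ uniformly, we obtain $\phi\circ T=f\circ\phi$ almost everywhere. In particular $\phi_*\mu$ is $f$-invariant, and hence equal to $\lambda$.

It remains to show that $\phi$ generates the $\sigma$-algebra of $X$. For $P\in\mathcal P_j$, let $F_P$ be the union of the sets $h_jR_j^iO_s$ such that $T^iY_s\subset P$, where the pairs $(Y_s,O_s)$ are those of the first refinement of $\mathcal M_j$. The compact sets $F_P$ are at mutual distance at least $\sigma_j>8\rho_j$, and $\phi_j(x)\in F_P$ for every $x\in P$ in the tower over $A_j$. By \eqref{close}, outside a set of measure $21\delta_j$, the atom of $\mathcal P_j$ containing $x$ is the unique $P$ with $d(\phi(x),F_P)\leq4\rho_j$.

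The partitions $\mathcal P_j$ increase and generate. Hence every measurable subset of $X$ agrees, up to a null set, with the preimage under $\phi$ of a Borel set. A factor map between Lebesgue spaces with this property is an isomorphism. This proves assertion (2) and completes the proof of Theorem \ref{T1}.\hfill$\square$

\end{document}
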